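\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\DA}{\mathcal{D}_A}
\newcommand{\pom}{\partial\Omega}

\begin{document}

\title[Rectifiability of non-divergence elliptic measure]{Absolute Continuity and Rectifiability of Elliptic Measure for Operators in Non-divergence Form}
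\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J25, 28A75, 31B15, 35R35, 42B20}
\keywords{Elliptic measure, non-divergence form equations, adjoint solutions, rectifiability, one-phase problem, two-phase problem, square Dini condition}

\begin{abstract}
We solve the one-phase and two-phase problems for the elliptic measure of a non-divergence form operator, in arbitrary bounded open subsets of $\ree$. The coefficients are assumed to be continuous, with square Dini mean oscillation at the boundary points under consideration. We show that elliptic measure is rectifiable on any set of finite $\Hn$ measure on which it is absolutely continuous with respect to $\Hn$, and on any set on which the elliptic measures of two disjoint open sets are mutually absolutely continuous. Both conclusions fail for every concave modulus of continuity which is not square Dini.
\end{abstract}

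\maketitle

{\small\tableofcontents}

\section{Introduction}\label{s1}

For the Laplace operator, it is by now well understood that absolute continuity of harmonic measure forces rectifiability. More precisely, Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM} proved that in any domain in $\ree$, harmonic measure is rectifiable on each set of finite $\Hn$ measure on which it is absolutely continuous with respect to $\Hn$ (the ``one-phase problem''). The same conclusion holds on a set on which the harmonic measures of two disjoint domains are mutually absolutely continuous (the ``two-phase problem''). This is due to Bishop \cite{B1} in the plane, and, following work of Kenig, Preiss and Toro \cite{KPT}, to Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT,AMTV} in general. These theorems answered questions raised in \cite{B2}; see \cite{T2} for a recent survey.

Both results have counterparts for operators in divergence form. H\"older continuous coefficients were treated by Prat, Puliatti and Tolsa \cite{PPT} and by Puliatti \cite{P}, and coefficients whose mean oscillation satisfies a Dini-type condition by Merlo, Mourgoglou and Puliatti \cite{MMP}. For rougher coefficients, there are results in uniform domains with Ahlfors regular boundary \cite{TZ,HMMTZ}, and results on tangent measures \cite{AM,GS}.

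In arbitrary domains, the rectifiability theorems just mentioned rest on the solution of the David-Semmes problem in codimension one \cite{NTV}, or on related criteria, applied to the gradient of the single layer potential. This approach meets a basic obstacle in non-divergence form. There, elliptic measure is tied to the Green function in its {\em adjoint} variable, and adjoint solutions have no more smoothness than the coefficients (for the operator $a(X)\Delta$, the function $1/a$ is one). When the coefficients are merely continuous, even the usual pointwise bounds for the Green function may fail \cite{Ba}; they do hold under Dini mean oscillation \cite{HK}. Sufficient conditions for absolute continuity in Lipschitz domains were obtained by Rios \cite{R} and by Dindo\v{s} and Wall \cite{DW}, but we know of no result in the converse direction.

Our purpose here is to settle both problems in non-divergence form, under an optimal condition on the modulus of continuity. We consider
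\begin{equation}\label{eqL}
L:=A:\nabla^2=\sum_{k,l=1}^{n+1}a_{kl}(X)\,\partial_k\partial_l\,,\qquad n\geq 1,
\end{equation}
where $A$ is real, symmetric and continuous in $\ree$, and for some $\Lambda\geq 1$,
\begin{equation}\label{eqell}
\Lambda^{-1}|\xi|^2\leq A(X)\xi\cdot\xi\leq\Lambda|\xi|^2,\qquad X,\xi\in\ree.
\end{equation}
To state our theorems, we let $A_{x,r}$ denote the mean of $A$ over $B(x,r)$, and set
\[
\alpha_A(x,r):=\Big(\fint_{B(x,r)}|A-A_{x,r}|^2\Big)^{1/2},\qquad
\DA:=\Big\{x:\int_0^1\alpha_A(x,r)^2\,\frac{dr}{r}<\infty\Big\}.
\]
The remaining terminology is explained at the end of this section.

\begin{theorem}\label{t1}
Let $L$ be as in \eqref{eqL}-\eqref{eqell}, let $\Omega\subset\ree$ be a bounded open set, and let $\omega$ be elliptic measure for $L$, with some pole in $\Omega$. Let $E\subset\pom\cap\DA$ be a Borel set with $\Hn(E)<\infty$. If $\omega|_E\ll\Hn|_E$, then $\omega|_E$ is $n$-rectifiable.
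\end{theorem}

\begin{theorem}\label{t2}
Let $L$ be as in \eqref{eqL}-\eqref{eqell}, and let $\Omega_1,\Omega_2\subset\ree$ be disjoint bounded open sets, with elliptic measures $\omega_1,\omega_2$. Let $E\subset\pom_1\cap\pom_2\cap\DA$ be a Borel set. If $\omega_1|_E\ll\omega_2|_E\ll\omega_1|_E$, then $\omega_1|_E$ and $\omega_2|_E$ are $n$-rectifiable. In particular, they are absolutely continuous with respect to $\Hn$.
\end{theorem}

We impose no thickness, connectivity or Wiener regularity condition on the open sets. Note that $\DA=\ree$ if $A$ has Dini mean oscillation, and also if $A$ has a modulus of continuity $\varpi$ with $\int_0^1\varpi(r)^2\,dr/r<\infty$. The latter condition cannot be relaxed.

\begin{theorem}\label{t3}
Let $\varpi$ be continuous, concave and non-decreasing on $[0,\infty)$, with $\varpi(0)=0$ and $\int_0^1\varpi(r)^2\,dr/r=\infty$. For each $n\geq1$, there exist an operator $L$ as in \eqref{eqL}-\eqref{eqell} with $|A(X)-A(Y)|\leq\varpi(|X-Y|)$, disjoint bounded domains $\Omega_1,\Omega_2$, and a purely $n$-unrectifiable Borel set $E\subset\pom_1\cap\pom_2$ with $0<\Hn(E)<\infty$, on which $\omega_1$, $\omega_2$ and $\Hn$ are mutually absolutely continuous.
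\end{theorem}

Thus, for the modulus $(\log 1/r)^{-\gamma}$, each of the two problems has an affirmative answer if and only if $\gamma>1/2$.

\begin{remark}
Suppose that $A$ is continuous and belongs to $H^{1/2}_{loc}$. If $\mu$ has compact support and $\mu(B(x,r))\leq r^n$ for all balls, then by Fubini's theorem, for a large ball $B$,
\[
\int\!\!\int_0^1\alpha_A(x,r)^2\,\frac{dr}{r}\,d\mu(x)\lesssim\int_B\int_B\frac{|A(X)-A(Y)|^2}{|X-Y|^{n+2}}\,dX\,dY<\infty .
\]
By Frostman's lemma, $\Hn(\ree\setminus\DA)=0$. For such coefficients, the requirement $E\subset\DA$ may therefore be dropped from Theorem \ref{t1}.
\end{remark}

\begin{remark}
Our proofs use neither \cite{NTV} nor a monotonicity formula; singular integrals appear only on Lipschitz graphs. Given a compact set $F$ of positive elliptic measure, we find a scale at which the Green function is nearly linear on a half-space, and we consider the lowest $1$-Lipschitz graph lying above $F$. We then show that the averaged gradient of the Green function stays nearly constant along most approaches to the graph, and that this forces the graph to meet $F$ in a set of positive measure. The square Dini condition enters only through Proposition \ref{prop}, which compares adjoint solutions with Newtonian potentials. In proving it, we correct the test functions, so that the adjoint solution is never differentiated.
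\end{remark}

We complete this section with notation and definitions. Section \ref{s2} contains some lemmas on adjoint solutions, and the statement of Proposition \ref{prop}. From these we deduce Theorems \ref{t1} and \ref{t2}, in Sections \ref{s3} and \ref{s4}. The proposition is proved in Section \ref{s5}, and Theorem \ref{t3} in Section \ref{s6}.

\medskip
\noindent{\bf Notation and Definitions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item Points of $\ree$ are written $X=(X',X_{n+1})$. We set $e:=(0,\dots,0,1)$ and $B_r:=B(0,r)$.
\item The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, may depend on $n$, $\Lambda$ and parameters already fixed, but never on the index $j$ of a sequence.
\item We fix $q:=(2n+2)/(2n+1)$, so that $q<(n+1)/n$ and $q'>n+1$. We write
\[
[U]_{x,r}:=\fint_{B(x,r)}|U|\,,\qquad [U]_{x,r,q}:=\Big(\fint_{B(x,r)}|U|^q\Big)^{1/q}.
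\]
\item $\E$ is the standard fundamental solution, with $\Delta\E=\delta_0$. We fix a smooth radial function $\psi$ with integral $1$, positive in $B_1$ and zero elsewhere, and set $\psi_r:=r^{-n-1}\psi(\cdot/r)$.
\item $L^*U=\nu$ means that $\int U\,L\phi=\int\phi\,d\nu$ for all test functions $\phi$.
\end{list}

\begin{definition}[{\bf Rectifiability}]
A set is $n$-rectifiable if it is covered, up to an $\Hn$-null set, by countably many Lipschitz images of $\mathbb{R}^n$. It is purely $n$-unrectifiable if it meets every such image in an $\Hn$-null set. A measure is $n$-rectifiable if it is absolutely continuous with respect to $\Hn$, and is carried by an $n$-rectifiable set.
\end{definition}

\begin{definition}[{\bf Elliptic measure and Green function}]
Let $\Omega$ be bounded and open, let $X_0\in\Omega$, and consider the diffusion with generator $L$ started at $X_0$ (see \cite[Chapter 7]{SV}). Elliptic measure $\omega=\omega^{X_0}$ is its exit distribution from $\Omega$; it represents the solution of the continuous Dirichlet problem whenever that solution exists. The Green function $G$ is the density of the expected occupation measure before the exit time. Thus $G\geq0$, $G=0$ off $\Omega$, and $G\in L^{(n+1)/n}$ by the Aleksandrov-Krylov estimate \cite[Chapter 2]{K}. By Dynkin's formula,
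\begin{equation}\label{dynkin}
\int_\Omega G\,L\phi=\int\phi\,d\omega-\phi(X_0)
\end{equation}
for $\phi\in C^2(\ree)$. In particular, $L^*G=\omega$ away from the pole. By exhaustion and monotone convergence, \eqref{dynkin} also holds if $\phi\in C(\overline\Omega)\cap C^2(\Omega)$ and $L\phi\geq0$ in $\Omega$.
\end{definition}

\begin{definition}[{\bf Rescaling}]\label{defresc}
Suppose that $L^*U=\nu$, and let $F$ be a set. Given points $x_j$ and numbers $r_j,c_j>0$, we put
\[
A_j:=A(x_j+r_j\,\cdot),\quad U_j:=c_jU(x_j+r_j\,\cdot),\quad \nu_j:=c_jr_j^{1-n}\nu(x_j+r_j\,\cdot),\quad F_j:=\frac{F-x_j}{r_j}.
\]
Then $L_j^*U_j=\nu_j$, where $L_j:=A_j:\nabla^2$. In our applications the poles leave every bounded set, and we shall ignore them.
\end{definition}

\begin{definition}[{\bf Envelope and tips}]\label{defenv}
Let $F$ be compact, with $0\in F$. The {\em envelope} of $F$ is the graph $\Gamma$ of the $1$-Lipschitz function
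\[
\varphi(y'):=\max\big\{z_{n+1}-|y'-z'|:\ z\in F\cap\overline{B}_{10}\big\}.
\]
For $y\in\Gamma$, we fix a point $z=z(y)$ attaining the maximum, call it the {\em tip} of $y$, and set
\[
\tau=\tau(y):=z_{n+1}-y_{n+1}=|z'-y'|.
\]
The open region above $\Gamma$ is disjoint from $F\cap\overline B_{10}$, and it contains the cone $\C(y):=\{X:X_{n+1}-y_{n+1}>|X'-y'|\}$.
\end{definition}

\begin{remark}\label{renv}
Let $F_j$ be compact sets containing $0$. Suppose that they accumulate only in $\{X_{n+1}\leq0\}$, and that $\dist(X,F_j)\to0$ whenever $X_{n+1}=0$. It is then immediate that for their envelopes, $\varphi_j(y')\to0$ and $\tau(y)\to0$, uniformly for $|y'|\leq2$.
\end{remark}

\section{Preliminaries}\label{s2}

Let $U\in L^q_{loc}$, let $\eta\in C_c^\infty$, and suppose that $L^*U=\nu$ is a signed measure near $\supp\eta$. Testing with $\eta\phi$, we find that
\begin{equation}\label{test}
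\int\eta\,U\,L\phi=\int\eta\,\phi\,d\nu-\int U\,\big(2A\nabla\eta\cdot\nabla\phi+\phi\,L\eta\big).
\end{equation}
By density, this holds for all $\phi\in W^{2,q'}_{loc}\subset C^1$.

\begin{lemma}\label{lcomp}
There is $\eps_0=\eps_0(n,\Lambda)>0$ with the following property. Let $A_0$ be a constant symmetric matrix satisfying \eqref{eqell}. If $|A-A_0|\leq\eps_0$ and $L^*U=\nu$ in $B_2$, with $U\in L^q(B_2)$, then
\[
\|U\|_{L^q(B_1)}\leq C\big(\|U\|_{L^1(B_2)}+|\nu|(B_2)\big).
\]
If $A_j\to A_0$ uniformly in $B_2$, and the right hand side is bounded for $U_j,\nu_j$, then a subsequence of $U_j$ converges in $L^q(B_1)$. Its limit $U$ satisfies $A_0:\nabla^2U=\lim\nu_j$ in $B_1$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and let $\E_0$ be the fundamental solution of $A_0:\nabla^2$. By \eqref{test},
\[
\eta U=\sum_{k,l}\partial_k\partial_l\E_0*\big((A_0-A)_{kl}\,\eta U\big)+\E_0*\big(\eta\nu+2\dv(UA\nabla\eta)-UL\eta\big).
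\]
By the Calder\'on-Zygmund inequality, the first term has $L^q$ norm at most $C\sup_{B_2}|A-A_0|\,\|\eta U\|_q$, and may be absorbed. Since $\E_0,\nabla\E_0\in L^q_{loc}$, convolution with either kernel maps bounded sets of measures on $B_2$ into precompact subsets of $L^q(B_2)$. Both assertions follow.
\end{proof}

Since $A$ is uniformly continuous near $\overline\Omega$, the lemma applies in all small balls centered on $\pom$. Testing $L^*G=\omega$ with a cutoff function, and then using the lemma, we obtain $r_0>0$ such that
\begin{equation}\label{basic}
\omega(B(x,r))\leq Cr^{n-1}[G]_{x,2r}\,,\qquad [G]_{x,r,q}\leq C[G]_{x,4r}\,,\qquad x\in\pom,\ r\leq r_0.
\end{equation}
We shall decrease $r_0$ finitely many times, without further comment.

\begin{lemma}[Linear Growth]\label{lgrowth}
Let $K\subset\pom$ be compact, with $\omega(B(z,r))\leq Mr^n$ for all $z\in K$ and $r>0$. If $x\in K$ and $\limsup_{r\to0}r^{-n}\omega(K\cap B(x,r))>0$, then $[G]_{x,r,q}\leq CMr$ for all $r\leq r_0$.
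\end{lemma}

\begin{proof}
After an affine change of variable, $x=0$ and $A(0)=I$. Let $s:=n-1/2$. Since $\Delta|X|^{-s}=\frac s2|X|^{-s-2}$, we have $L|X-z|^{-s}\geq c|X-z|^{-s-2}$ for $X\neq z$ and $|X|\leq Cr_0$. For $\ell>0$, let $\Psi_\ell$ be smooth and convex, with $\Psi_\ell=0$ on $(-\infty,\ell]$ and $\Psi_\ell'=1$ on $[2\ell,\infty)$.

By hypothesis, there are $\theta>0$ and arbitrarily small $\rho$ for which $\mu:=\omega|_{K\cap B_\rho}$ has mass $\|\mu\|\geq\theta\rho^n$. The potential $P:=|\cdot|^{-s}*\mu$ is continuous, smooth in $\Omega$, and bounded by $CM\rho^{1/2}$. On $B_\rho$ we have $P\geq\|\mu\|(2\rho)^{-s}=:2\ell$. Hence $\phi:=\Psi_\ell(P)$ is supported in $B_{C\rho}$, and $L\phi\geq c\theta\rho^{-3/2}1_{B_\rho}$ in $\Omega$. By \eqref{dynkin},
\begin{equation}\label{sparse}
[G]_{0,\rho}\leq CM^2\theta^{-1}\rho\,.
\end{equation}

Next, let $k$ be smooth, with $k=|X|^{-s}$ off $B_1$ and $1\leq k\leq|X|^{-s}$ in $B_1$. For $\rho<r\leq r_0$, we now take $\phi:=\Psi_\ell(\rho^{-s}k(\cdot/\rho))$, with $2\ell:=r^{-s}$. Then
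\[
0\leq\phi\leq|X|^{-s}1_{B_{Cr}},\qquad L\phi\geq cr^{-s-2}1_{B_r}-C\rho^{-s-2}1_{B_\rho}.
\]
Thus \eqref{dynkin} yields $r^{-1/2}[G]_{0,r}\lesssim Mr^{1/2}+\rho^{-1/2}[G]_{0,\rho}$. We let $\rho\to0$ through the radii in \eqref{sparse}, and apply \eqref{basic}.
\end{proof}

\begin{lemma}\label{lblow}
Let $K\subset\pom$ be compact, with $[G]_{z,r,q}\leq Mr$ for $z\in K$ and $r\leq r_0$. Suppose that $x_j\in K$, $x_j\to x_0$, $r_j\to0$, and that $\omega(B(x_j,Rr_j)\setminus K)=o(r_j^n)$ for every $R$. Then a subsequence of $r_j^{-1}G(x_j+r_j\,\cdot)$ converges in $L^q_{loc}$ to a $CM$-Lipschitz function $U\geq0$, which solves $A(x_0):\nabla^2U=0$ in $\{U>0\}$. Moreover, $U$ vanishes at every accumulation point of the sets $(K-x_j)/r_j$ along that subsequence, and in particular at $0$.
\end{lemma}

\begin{proof}
By \eqref{basic} and Lemma \ref{lcomp}, a subsequence converges to a subsolution $U\geq 0$ of the constant coefficient equation. Let $Z$ be the closed set of accumulation points. Then $U$ is a solution off $Z$, and $[U]_{z,r}\leq Mr$ for all $z\in Z$ and $r>0$. By the sub-mean value inequality, $U\leq CM\dist(\cdot,Z)$. The interior gradient estimate completes the proof.
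\end{proof}

For a finite signed measure $\mu$ on $\ree$, we set
\[
T_*\mu(y):=\sup_{r>0}\Big(r^{-n}|\mu|(B(y,r))+\sup_{|Y-y|\leq5r}|\nabla\E*\psi_r*\mu(Y)|\Big).
\]
By standard kernel estimates, $T_*\mu(y)$ is dominated by the sum of $\sup_r r^{-n}|\mu|(B(y,r))$ and the maximal $n$-dimensional Riesz transform of $\mu$ at $y$. The following are therefore classical consequences of the theorem of Coifman, McIntosh and Meyer \cite{CMM}; see \cite[Part III]{Dav} and \cite[Chapter 2]{T1}.

\begin{lemma}\label{lriesz}
Let $\Gamma$ be a $1$-Lipschitz graph.
\begin{enumerate}
\item $\Hn(\{y\in\Gamma:T_*\mu(y)>\lambda\})\leq C\|\mu\|/\lambda$ for all $\lambda>0$.
\item If $\mu\geq0$ is supported in $B_{20}$, and $\mu(B(X,r))\leq Mr^n$ for all balls, then $\|T_*\mu\|_{L^4(\Gamma\cap B_{20})}\leq CM$.
\end{enumerate}
\end{lemma}

We now formulate our main tool. Suppose that we are given the following data.
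\begin{list}{}{\leftmargin=1.1cm \labelwidth=0.9cm \itemsep=0.1cm}
\item[(H1)] Continuous symmetric matrices $A_j$, tending to $I$ locally uniformly, and compact sets $F_j$, such that $\sup_{z\in F_j}\int_0^R\alpha_{A_j}(z,t)^2\,dt/t\to0$ for every $R<\infty$.
\item[(H2)] Functions $U_j\to U_\infty$ in $L^q_{loc}(\ree)$, with $L_j^*U_j=\nu_j$ in $B_{20}$ and $\sup_j|\nu_j|(B_{20})<\infty$.
\item[(H3)] Graphs $\Gamma_j$ of $1$-Lipschitz functions $\varphi_j$, with $|\varphi_j(0)|\leq1$.
\end{list}
From now on, we fix $\eta\in C_c^\infty(B_{20})$, with $0\leq\eta\leq1$ and $\eta=1$ on $B_{10}$. Set
\begin{equation}\label{defV}
H_j:=\E*\big(2\dv(U_j\nabla\eta)-U_j\Delta\eta\big),\qquad V_j:=\E*(\eta\nu_j)+H_j.
\end{equation}
If $L_j$ were the Laplacian, $V_j$ would equal $\eta U_j$. In general, $V_j\to\eta U_\infty$ in the sense of distributions. The functions $H_j$ are harmonic in $B_{10}$, and converge locally uniformly there.

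Given $M\geq1$, we say that a pair $(y,r)$ is {\em admissible} (for the index $j$) if $y\in\Gamma_j$, $|y'|\leq2$, $0<r\leq1$, and
\begin{equation}\label{adm}
\dist(y,F_j)\leq Mr\,,\qquad [U_j]_{y,t,q}\leq Mt\quad\text{for } r\leq t\leq1.
\end{equation}

\begin{proposition}\label{prop}
Assume {\rm (H1)-(H3)}, and fix $M\geq1$ and $\theta>0$. Let $S_j$ be the set of those $y$ for which there are an admissible pair $(y,r)$, and a point $Y$ with $|Y-y|\leq4r$, such that
\[
|\nabla(U_j-V_j)*\psi_r(Y)|\geq\theta.
\]
Then $\Hn(S_j)\to0$.
\end{proposition}

Here $\Hn$ is understood as an outer measure. We postpone the proof until Section \ref{s5}.

\section{Proof of Theorem \ref{t1}}\label{s3}

Suppose that the theorem is false. Discarding the rectifiable part of $E$, we may assume that $E$ is purely $n$-unrectifiable, and that $\omega(E)>0$. By \cite[Theorem 6.2]{M} and differentiation of measures, $0<\limsup_{r\to0}r^{-n}\omega(B(x,r))<\infty$ for $\omega$-a.e. $x\in E$. By Lemma \ref{lgrowth}, we may then find $M$, and a compact set $K\subset E$ of such points, with $\omega(K)>0$ and
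\begin{equation}\label{growth}
\omega(B(x,r))\leq Mr^n,\qquad [G]_{x,r,q}\leq Mr\,,\qquad x\in K,\ r\leq r_0.
\end{equation}

For $x\in K$ and $N\in\mathbb{N}$, set
\[
m_N(x,r):=\sup_{|Y-x|\leq Nr}|A(x)^{1/2}\nabla G*\psi_r(Y)|\,,\qquad m(x):=\sup_N\limsup_{r\to0}m_N(x,r).
\]
At $\omega$-a.e. $x\in K$, we have $\omega(B(x,r)\setminus K)=o(r^n)$, so that Lemma \ref{lblow} applies with $x_j\equiv x$. The family of limits $U$ so obtained is invariant under $U\mapsto U(\lambda\,\cdot)/\lambda$. Hence $m(x)$ is the supremum of $\|A(x)^{1/2}\nabla U\|_\infty$ over this family. In particular $m(x)<\infty$, and $m(x)>0$ because the upper density of $\omega$ is positive.

By the theorems of Lusin and Egorov, there is a compact set $F\subset K$ with $\omega(F)>0$, on which $m$ is continuous, and on which, uniformly as $r\to0$,
\begin{equation}\label{egorov}
\frac{\omega(B(x,r)\setminus K)}{r^n}\to0,\quad \int_0^r\alpha_A(x,t)^2\frac{dt}{t}\to0,\quad \big(m_N(x,r)-m(x)\big)^+\to0,
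\end{equation}
the last for each $N$. Fix $x_0\in F$ with $\omega(B(x_0,r)\setminus F)=o(r^n)$.

By a {\em blow-up} we shall mean an $L^q_{loc}$ limit $U$ of $G_j:=r_j^{-1}G(x_j+r_j\,\cdot)$, where $x_j\in F$, $x_j\to x_0$ and $r_j\to0$. We call it {\em centered} if $x_j\equiv x_0$. By \eqref{egorov}, Lemma \ref{lblow} applies to every such sequence. Also, given $\lambda>0$ and $Y$, for $N\geq|Y|/\lambda$ we have
\[
|A(x_0)^{1/2}\nabla U*\psi_\lambda(Y)|\leq\limsup_j m_N(x_j,\lambda r_j)\leq m(x_0).
\]
We now make a linear change of variable, and multiply $G$ and $\omega$ by a constant, so that $A(x_0)=I$ and
\begin{equation}\label{lip}
\sup\big\{\|\nabla U\|_\infty: U\text{ a blow-up}\big\}=\sup\big\{\|\nabla U\|_\infty: U\text{ a centered blow-up}\big\}=1.
\end{equation}
This preserves \eqref{growth} (with new constants), the first two limits in \eqref{egorov}, and the density property of $x_0$. We shall have no further use for $m_N$.

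The argument rests on two claims. We use the notation of Definitions \ref{defresc} and \ref{defenv}, with $c_j=1/r_j$.

\medskip
\noindent\textbf{Claim 1}: After a rotation, there are $x_j\in F$ and $r_j>0$, with $x_j\to x_0$ and $r_j\to0$, such that $\omega_j(B_R\setminus F_j)\to0$ for every $R$, and $G_j$ converges to a blow-up $U_\infty$ which equals $X_{n+1}$ in the upper half-space.
\medskip

Fix this sequence, and let $\Gamma_j$ be the envelope of $F_j$. The sets $F_j$ accumulate only in $\{U_\infty=0\}$. Since $U_\infty\geq0$, the hyperplane $\{X_{n+1}=0\}$ lies in the support of $\Delta U_\infty=\lim\omega_j|_{F_j}$. Thus Remark \ref{renv} applies.

\medskip
\noindent\textbf{Claim 2}: There is $\theta>0$ such that, for large $j$, and uniformly for $y\in\Gamma_j\setminus F_j$ with $|y'|\leq2$,
\begin{align}
|\nabla G_j*\psi_{r}(y)|&\leq1+o(1),\qquad r:=\tfrac12\dist(y,F_j),\label{c2a}\\
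\partial_{n+1}G_j*\psi_{\tau/8}\big(y+\tfrac\tau2e\big)&\leq1-\theta,\qquad \tau:=\tau(y).\label{c2b}
\end{align}

Let us first see how the claims lead to a contradiction. Conditions (H1)-(H3) hold with $U_j=G_j$ and $\nu_j=\omega_j$. By \eqref{growth}, the bounds \eqref{adm} hold, with a fixed constant, whenever $\dist(y,F_j)\leq12r$. This covers the radii in both \eqref{c2a} and \eqref{c2b}. Set
\[
W_j:=\E*(\eta\,\omega_j|_{F_j})+H_j\,,\qquad w_j:=1-\partial_{n+1}W_j\,.
\]
These functions are harmonic in $B_{10}\setminus F_j$, and $V_j-W_j$ is the potential of a measure whose mass tends to $0$. In particular, $w_j\to0$ locally uniformly in the upper half of $B_{10}$.

By Proposition \ref{prop} and Lemma \ref{lriesz}-(1), we may replace $G_j$ by $W_j$ in \eqref{c2a} and \eqref{c2b}, with an error $o(1)$, for all $y$ outside a Borel set $S_j$ with $\Hn(S_j)\to0$. Since $F$ is purely unrectifiable, $\Hn(\Gamma_j\cap F_j)=0$, and we include $\Gamma_j\cap F_j$ in $S_j$. The balls over which we average do not meet $F_j$, so the mean value property gives
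\begin{equation}\label{wj}
w_j(y)\geq-o(1),\qquad w_j\big(y+\tfrac{\tau(y)}2e\big)\geq\tfrac\theta2\,,\qquad y\in\Gamma_j\setminus S_j,\ |y'|\leq2.
\end{equation}

Consider the domains $D_j:=\{|X'|<2,\ \varphi_j(X')<X_{n+1}<2\}$, which have uniformly bounded Lipschitz character. Let $\lambda_j$ be harmonic measure for the Laplacian in $D_j$, with pole $e$. By Dahlberg's theorem \cite{Dah}, $\lambda_j$ has a density which is bounded in $L^2(\partial D_j)$, uniformly in $j$.

The functions $\sup_{0<t<1}|w_j(\cdot+te)|$ are bounded in $L^4(\partial D_j)$. On $\Gamma_j$, this follows from Lemma \ref{lriesz}-(2) and the mean value property. On the rest of the boundary, we use the estimate
\[
|w_j(X)|\leq C\log\frac{C}{X_{n+1}-\varphi_j(X')},
\]
which is a consequence of \eqref{growth}. The translates $w_j(\cdot+te)$ are harmonic near $\overline{D}_j$. Letting $t\to0$, we see that $w_j$ is the Poisson integral of its values on $\partial D_j\setminus F_j$.

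By \eqref{wj} and the interior convergence of $w_j$, the negative part $w_j^-$ tends to $0$ in measure on $\partial D_j$. By the $L^4$ bound it does so in $L^2(\partial D_j)$, and hence in $L^1(\lambda_j)$. Consequently,
\[
\int|w_j|\,d\lambda_j=w_j(e)+2\int w_j^-\,d\lambda_j\longrightarrow0.
\]
The non-tangential maximal function of a Poisson integral satisfies a weak $(1,1)$ bound with respect to $\lambda_j$ (see \cite[Section 5]{JK}). Setting $\Delta_j:=\Gamma_j\cap\{|y'|\leq1\}$, we deduce from the second inequality in \eqref{wj} that $\lambda_j(\Delta_j\setminus S_j)\to0$. By Dahlberg's theorem again, $\lambda_j(S_j)\to0$. But $\lambda_j(\Delta_j)\geq c>0$. This contradiction proves the theorem, subject to the two claims.

Before turning to these, we note a rigidity property. If $U$ is a blow-up, and $\nabla U$ equals a unit vector $\xi$ on an open ball $B$, then for some $b\geq0$,
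\begin{equation}\label{rigid}
B\subset\{\xi\cdot X>b\},\qquad U(X)=\xi\cdot X-b\quad\text{in }\{\xi\cdot X>b\}.
\end{equation}
Indeed, $U=\xi\cdot X-b$ in $B$ for some $b$, and the inclusion holds because $U\geq0$. The set of points of the half-space near which the identity holds is open. It is also relatively closed, since $U$ is real analytic where it is positive. Finally, $b\geq0$ because $U(0)=0$.

\begin{proof}[Proof of Claim 1]
We blow up where the gradient is nearly maximal, a device which goes back to Alt and Caffarelli \cite{AC}; see also \cite{LV,HLMN}. By \eqref{lip}, there are centered blow-ups $U^k$, and points $Y^k$, with $U^k(Y^k)>0$ and $|\nabla U^k(Y^k)|\to1$. The support of $\Delta U^k$ is non-empty, by Liouville's theorem. Let $z^k$ be one of its points nearest to $Y^k$, and set $t_k:=|Y^k-z^k|>0$.

Since $\omega(B(x_0,r)\setminus F)=o(r^n)$, the point $z^k$ is a limit of points of the rescaled copies of $F$. Therefore $\widetilde U^k:=t_k^{-1}U^k(z^k+t_k\,\cdot)$ is a blow-up, along a sequence for which $\omega_j(B_R\setminus F_j)\to0$ for every $R$. By a diagonal argument, the same is true of a locally uniform subsequential limit $U_\infty$ of the $\widetilde U^k$.

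The function $U_\infty$ is harmonic in a ball $B(Y,1)$ with $|Y|=1$, and $|\nabla U_\infty(Y)|=1$. By \eqref{lip} and the strong maximum principle, its gradient is constant in that ball. Thus \eqref{rigid} holds, and $b=0$ because $0\in\partial B(Y,1)$.
\end{proof}

\begin{proof}[Proof of Claim 2]
If \eqref{c2a} fails along a subsequence, we rescale $G_j$ by the factor $r$, about a point of $F_j$ nearest to $y$. This produces a blow-up with $\|\nabla U\|_\infty>1$, contrary to \eqref{lip}.

If there is no $\theta$ for which \eqref{c2b} holds, we rescale by the factor $\tau$, about the tip of $y$. This produces a blow-up $U$, and a point $Y$ with $Y_{n+1}=-1/2$, such that $\partial_{n+1}U*\psi_{1/8}(Y)\geq1$. By \eqref{lip}, $\nabla U=e$ in $B(Y,1/8)$. Since this ball lies in the lower half-space, we contradict \eqref{rigid}.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

Suppose that $\omega_1|_E$ is not $n$-rectifiable. We remove from $E$ a Borel subset of maximal measure on which $\omega_1$ is $n$-rectifiable. Then $\omega_1(E)>0$, and $\omega_1|_E\perp\Hn|_\Gamma$ for every $n$-rectifiable Borel set $\Gamma$. On the set where $\omega_1$ has positive upper $n$-density, $\Hn\ll\omega_1$ (see \cite[Theorem 6.9]{M}). Hence, for every such $\Gamma$,
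\begin{equation}\label{null}
\Hn\big(\big\{x\in E\cap\Gamma:\ \limsup_{r\to0}r^{-n}\omega_1(B(x,r))>0\big\}\big)=0.
\end{equation}

Let $G_1,G_2$ be the two Green functions, and let $h:=d\omega_2/d\omega_1$, so that $0<h<\infty$ a.e. on $E$. By differentiation of measures, and the theorems of Lusin and Egorov, there is a compact set $F\subset E$ with $\omega_1(F)>0$, having the following properties. The function $h$ is positive and continuous on $F$. For each $x\in F$, $\liminf_{r\to0}r^{-n-1}\omega_1(B(x,r))>0$. Finally, uniformly for $x\in F$,
\[
\frac{|\omega_1-h(x)^{-1}\omega_2|(B(x,r))}{\omega_1(B(x,r))}\to0,\qquad\int_0^r\alpha_A(x,t)^2\frac{dt}t\to0\qquad\text{as }r\to0.
\]
Set $U^x:=G_1-G_2/h(x)$. Since $G_1G_2=0$, we have $(U^x)^+=G_1$. By \eqref{basic}, for $x\in F$ and small $r$,
\begin{equation}\label{two}
|L^*U^x|(B(x,r))\leq\eps(r)\,r^{n-1}[U^x]_{x,2r}\,,\qquad [G_i]_{x,r}\geq c(x)\,r^2,\quad i=1,2,
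\end{equation}
where $c(x)>0$, and $\eps(r)\to0$ independently of $x$.

Fix a point $x_0\in F$ of $\omega_1$-density of $F$, and write $U:=U^{x_0}$, $\nu:=\omega_1-h(x_0)^{-1}\omega_2$ and $\omega:=\omega_1$. Again we isolate two claims.

\medskip
\noindent\textbf{Claim 3}: Let $x_j\in F$, $x_j\to x_0$, $r_j\to0$ and $c_j>0$. If $c_jU(x_j+r_j\,\cdot)$ converges in $L^1$, near the origin, to a continuous function $H$, then $H(0)=0$.

\medskip
\noindent\textbf{Claim 4}: After a linear change of variable, $A(x_0)=I$, and there are $x_j,r_j,c_j$ as in Claim 3 such that $U_j\to X_{n+1}$ in $L^q_{loc}$, and such that the measures $\mu_j:=|\nu_j|+\omega_j|_{\ree\setminus F_j}$ satisfy $\mu_j(B_R)\to0$ for every $R$.
\medskip

Assume these for now, and let $\Gamma_j$ be the envelope of $F_j$. By Claim 3, the sets $F_j$ accumulate only in the hyperplane $\{X_{n+1}=0\}$. That hyperplane is the support of $\Delta X_{n+1}^+=\lim\omega_j|_{F_j}$. Hence Remark \ref{renv} applies, and (H1)-(H3) hold. In \eqref{defV}, we have $H_j\to X_{n+1}$ in $B_{10}$. By Lemma \ref{lriesz}-(1), there are sets $S_j'$ with $\Hn(S_j')\to0$ such that, uniformly for $y\in\Delta_j:=(\Gamma_j\cap\{|y'|\leq1\})\setminus S_j'$ and $0<t\leq1$,
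\begin{equation}\label{good}
\mu_j(B(y,t))\leq o(1)\,t^n,\qquad\nabla V_j*\psi_t(y)=e+o(1).
\end{equation}

For $y\in\Delta_j$, with tip $z$, we set
\[
\beta(y,t):=t^{-1}\big[U_j-(X_{n+1}-z_{n+1})\big]_{z,t,q}\,.
\]
For each $t_0>0$, this tends to $0$ uniformly in $y$ and in $t\in[t_0,3]$. Let $\theta\in(0,1)$ be a small dimensional constant, to be chosen. Let $S_j''$ be the set of $y\in\Delta_j$ such that $\beta(y,t)\geq\theta$ for some $t\in(0,1]$ with $t\geq\tau(y)$, and let $r=r(y)$ be the largest such $t$. Then $r\to0$ uniformly. For large $j$ we have $\beta(y,r)=\theta$, and $\beta(y,t)\leq\theta$ for $r\leq t\leq3$. Since $|y-z|\leq2r$, the pair $(y,r)$ is admissible, with a dimensional constant $M$.

Take any sequence of points $y\in S_j''$, with $j\to\infty$, and consider $r^{-1}U_j(z+r\,\cdot)$. The $L^q$ average of this function over $B_R$ is at most $2R$, for $1\leq R\leq1/r$. By \eqref{good} and Lemma \ref{lcomp}, a subsequence converges to an entire harmonic function of at most linear growth. By Claim 3, the limit has the form $\xi\cdot X$, and $|\xi-e|\geq\theta$ because $\beta(y,r)=\theta$. It follows that for large $j$,
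\[
|\nabla U_j*\psi_{r(y)}(y)-e|\geq\theta/2\,,\qquad y\in S_j''.
\]
By \eqref{good} and Proposition \ref{prop}, we conclude that $\Hn(S_j'')\to0$.

Now let $y\in\Delta_j\setminus S_j''$, and let $t\in(0,1]$, with $t\geq\tau=\tau(y)$. Let $B\subset B(z,t)$ be a ball of radius $t/10$, centered on the horizontal hyperplane through $z$, and let $\zeta$ be a standard bump function for $B$. Since $L_j^*U_j^+=\omega_j$ and $\beta(y,t)<\theta$,
\begin{equation}\label{mass}
\omega_j(B)\geq\int U_j^+L_j\zeta\geq\int(X_{n+1}-z_{n+1})^+\Delta\zeta-C\big(\theta+o(1)\big)t^n\geq c\,t^n,
\end{equation}
provided that $\theta$ is small and $j$ is large.

If $\tau>0$, we may take $t=2\tau$ and $B=B(y+\tau e,\tau/5)$. This ball lies in $\C(y)\cap B_{10}$, and so misses $F_j$. Then \eqref{mass} contradicts \eqref{good}, for large $j$. Hence $\tau=0$, that is, $y=z\in F_j$, and \eqref{mass} shows that $\omega_j(B(y,t))\geq ct^n$ for all $t\leq1$. Since $\Hn(\Delta_j\setminus S_j'')>0$ for large $j$, we have contradicted \eqref{null}.

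We are left with the two claims. The first plays the role of the connectivity argument for tangent measures in \cite{KPT}.

\begin{proof}[Proof of Claim 3]
We shall find $\sigma,r_1>0$ such that
\begin{equation}\label{nonconst}
[U^x-\gamma]_{x,r}>\sigma|\gamma|\,,\qquad x\in F,\quad r\leq r_1,\quad\gamma\neq0.
\end{equation}
This suffices. Indeed, $|U^{x_j}-U|\leq o(1)|U|$, by continuity of $h$. If $H(0)\neq0$, then \eqref{nonconst} would fail for $x=x_j$, $\gamma=H(0)/c_j$ and $r=\lambda r_j$, with $\lambda$ small and $j$ large.

A solution $u$ of a constant coefficient equation in $B_{1/4}$, with $[u-1]_{0,1/4}\leq4^{n+1}\sigma$, satisfies $|u(0)-1|\leq C\sigma$ and $[u-u(0)]_{0,\kappa}\leq C\kappa\sigma$ for $\kappa<1/8$. Fix $\kappa$ with $C\kappa\leq1/4$. By the first part of \eqref{two} and the compactness in Lemma \ref{lcomp}, for each small $\sigma$ there is then an $r_1>0$ with the following property: if $x\in F$, $r\leq r_1$, $\gamma\neq0$ and $[U^x-\gamma]_{x,r}\leq\sigma|\gamma|$, then $[U^x-\gamma']_{x,\kappa r}\leq\sigma|\gamma'|$ for some non-zero $\gamma'$ of the same sign as $\gamma$.

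Suppose that \eqref{nonconst} fails, say with $\gamma>0$. Since $U^x<0$ where $G_2>0$, iteration gives
\[
|\{G_2>0\}\cap B(x,t)|\leq\kappa^{-n-1}\sigma\,|B(x,t)|\,,\qquad t\leq r.
\]
By H\"older's inequality and \eqref{basic}, $[G_2]_{x,t}\leq C\sigma^{1/q'}[G_2]_{x,4t}$. We choose $\sigma$ so that $C\sigma^{1/q'}\leq4^{-3}$. Then $[G_2]_{x,t}=O(t^3)$, contrary to \eqref{two}. If $\gamma<0$, the same argument applies to $G_1$.
\end{proof}

\begin{proof}[Proof of Claim 4]
Since $[U]_{x_0,t}\gtrsim t^2$, there are $t_k\to0$ with $[U]_{x_0,8t_k}\leq8^3[U]_{x_0,t_k}$. We rescale about $x_0$, with radii $t_k$ and factors $1/[U]_{x_0,t_k}$. By \eqref{basic}, \eqref{two} and the choice of $x_0$, the rescalings of $\omega$ are bounded on $B_4$, while those of $|\nu|+\omega|_{\ree\setminus F}$ tend to zero there. By Lemma \ref{lcomp}, a subsequence of the rescaled functions converges in $L^q(B_2)$ to a solution $H\not\equiv0$ of $A(x_0):\nabla^2H=0$.

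By Claim 3, $H(0)=0$, so that $H$ takes positive values arbitrarily near $0$. Hence some ball in $\{H>0\}$ touches the zero set at a point $z\in B_1$, and $\nabla H(z)\neq0$ by Hopf's lemma. The point $z$ lies in the support of $A(x_0):\nabla^2H^+$, which is the limit of the rescalings of $\omega|_F$. Thus $z$ is a limit of points of the rescaled copies of $F$. As $\lambda\to0$, the functions $\lambda^{-1}H(z+\lambda\,\cdot)$ converge to a non-zero linear function. A diagonal argument, followed by a linear change of variable and a normalization of $c_j$, gives the claim.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{s5}

We shall need to replace a bounded harmonic function by a nearby solution of $Lu=0$. The next lemma, whose proof occupies the second half of this section, allows us to do so.

\begin{lemma}\label{lcorr}
For each $\sigma>0$ there is $\eps=\eps(n,\sigma)>0$ with the following property. Let $D$ be the region above an $11$-Lipschitz graph. Let $A$ be continuous and symmetric, with $A-I$ compactly supported in $D$, and suppose that
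\begin{equation}\label{small}
|A-I|\leq\eps\,,\qquad\sup_{x\in\partial D}\int_0^\infty\alpha_A\Big(x+te,\frac{t}{100}\Big)^2\,\frac{dt}t\leq\eps^2.
\end{equation}
If $h\in C(\overline D)$ is harmonic in $D$ and $|h|\leq1$, then there is $u\in W^{2,q'}_{loc}(D)$ such that $Lu=0$ and $|u-h|\leq\sigma$ in $D$.
\end{lemma}

Suppose that $\Hn(S_j)\geq\gamma>0$ along a subsequence. We suppress the index $j$. By the Vitali covering lemma, and by sorting according to coordinate directions, we find a unit vector $\xi$, finitely many admissible pairs $(y_i,r_i)$, and points $Y_i$ with $|Y_i-y_i|\leq4r_i$, such that the balls $B(y_i,20r_i)$ are disjoint, and
\[
\Sigma:=\sum_ir_i^n\geq c\gamma\,,\qquad\partial_\xi(U-V)*\psi_{r_i}(Y_i)\geq c\theta.
\]

\noindent{\bf Step 1: a bounded test function.} We dualize the weak type bound, as in Davie and \O ksendal \cite{DO}. Let $k_i(X):=r_i^n(\partial_\xi\E*\psi_{r_i})(Y_i-X)$, and consider the compact convex set
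\[
\mathcal K:=\Big\{\sum_ib_ik_i:\ 0\leq b_i\leq1,\ \sum_ib_ir_i^n\geq\Sigma/2\Big\}\subset C_0(\ree).
\]
Let $\|\mu\|\leq1$. On $\Gamma\cap B(y_i,r_i)$ we have $T_*\mu\geq r_i^{-n}|\int k_i\,d\mu|$. By Lemma \ref{lriesz}-(1), there is thus a dimensional constant $C_1$ such that the indices with $|\int k_i\,d\mu|>C_1r_i^n/\Sigma$ contribute at most $\Sigma/2$ to the sum $\Sigma$. Taking $b_i=0$ for these indices and $b_i=1$ for the others, we obtain $\phi\in\mathcal K$ with $\int\phi\,d\mu\leq C_1$. By the Hahn-Banach theorem, there is therefore a function $\phi_0=\sum b_ik_i\in\mathcal K$ with $\|\phi_0\|_\infty\leq C_1$. By \eqref{defV},
\begin{align}\label{J}
J&:=\int\eta\,U\Delta\phi_0-\int\eta\,\phi_0\,d\nu+\int U\big(2\nabla\eta\cdot\nabla\phi_0+\phi_0\Delta\eta\big)\\
&\phantom{:}=\sum_ib_ir_i^n\,\partial_\xi(U-V)*\psi_{r_i}(Y_i)\geq c\,\theta\gamma.\notag
\end{align}
We shall reach a contradiction by showing that $J=o(1)$.

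Define the Lipschitz functions
\[
s(X'):=\min_i\big(r_i+|X'-y_i'|\big),\qquad d(X):=X_{n+1}-\varphi(X'),\qquad\rho:=s+|d|.
\]
Then
\begin{equation}\label{rho}
\rho(X)\approx\min_i\big(r_i+|X-y_i|\big).
\end{equation}
On $B(y_i,5r_i)$ we have $r_i\leq s\leq6r_i$ and $|d|\leq8s$, by the separation of the balls. These balls contain the set where $\Delta\phi_0\neq0$. Consequently, $\phi_0$ is harmonic in the two Lipschitz domains $D^\pm:=\{\pm d>10s\}$, and $\rho^2|\Delta\phi_0|+\rho^3|\nabla\Delta\phi_0|\leq C$ everywhere. By interior estimates,
\begin{equation}\label{phi0}
|\phi_0|+\rho|\nabla\phi_0|+\rho^2|\nabla^2\phi_0|\leq C.
\end{equation}

\noindent{\bf Step 2: correction of the test function.} Using a Whitney partition of unity, we choose a smooth function $\chi$, with $0\leq\chi\leq1$ and $\rho|\nabla\chi|+\rho^2|\nabla^2\chi|\leq C$, which vanishes where $|d|\leq11s$ and equals $1$ where $|d|\geq12s$. Set
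\[
\widetilde A:=I+\chi\,\eta(\cdot/2)\,(A-I).
\]
Then $\widetilde A-I$ has compact support in $D^+\cup D^-$, and is uniformly $o(1)$.

Let us check the second condition in \eqref{small} for $D^+$. Fix $x\in\partial D^+$, and write $B^t:=B(x+te,t/100)$. If $t\leq s(x')/2$, then $\chi=0$ on $B^t$. If $t\geq C$, then $B^t$ misses $B_{40}$. In both cases $\widetilde A=I$ on $B^t$. The range $s(x')/2\leq t\leq3s(x')$ contributes $o(1)$ to the integral.

If $3s(x')\leq t\leq C$, then $\chi=1$ on $B^t$. Let $i$ attain the minimum defining $s(x')$, and let $z\in F_j$ satisfy $|z-y_i|\leq Mr_i$. Then $B^t\subset B(z,Ct)$, and
\[
\alpha_{\widetilde A}(x+te,t/100)\leq C\alpha_A(z,Ct)+o(1)\,t.
\]
By (H1), we conclude that \eqref{small} holds with $\eps=o(1)$. By symmetry, the same is true in $D^-$.

Lemma \ref{lcorr} now provides a function $u$ on $D^+\cup D^-$, with $\widetilde A:\nabla^2u=0$ and $|u-\phi_0|=o(1)$. Set $w:=\chi(u-\phi_0)$, extended by zero. On $\supp\chi$, the distance to $\partial D^\pm$ is comparable to $\rho$. Moreover, in $D^\pm$,
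\[
\widetilde A:\nabla^2(u-\phi_0)=(I-\widetilde A):\nabla^2\phi_0=o(1)\rho^{-2}.
\]
Interior $W^{2,q'}$ estimates \cite[Theorem 9.11]{GT} therefore give, for a small $c>0$, uniformly in $X$,
\begin{equation}\label{w}
|w(X)|+\rho(X)|\nabla w(X)|+\rho(X)^2\,[\nabla^2w]_{X,c\rho(X),q'}=o(1).
\end{equation}

\noindent{\bf Step 3: conclusion.} Let
\[
f:=L(\phi_0+w)-\Delta\phi_0=(A-I):\nabla^2\phi_0+Lw.
\]
In $B_{20}$, this function vanishes outside the layer $\{|d|\leq12s\}$. We cover the part of the layer lying in $B_{20}$ by balls $B(X_k,c\rho_k)$ centered in it, with $\rho_k:=\rho(X_k)$, such that the balls $B(X_k,c\rho_k/5)$ are disjoint. Since $\rho\approx s$ in the layer, the projections of these balls to $\mathbb{R}^n$ have bounded overlap. Hence $\sum\rho_k^n\leq C$.

On the $k$-th ball, the $L^q$ average of $U$ is at most $C\rho_k$, by \eqref{adm}, \eqref{rho} and (H2). The $L^{q'}$ average of $f$ is $o(1)\rho_k^{-2}$, by \eqref{phi0} and \eqref{w}. Thus
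\[
\int\eta\,|Uf|\leq o(1)\sum_k\rho_k^n=o(1).
\]
We apply \eqref{test} with $\phi=\phi_0+w$. Since $|\nu|(B_{20})\leq C$, and $\rho\gtrsim1$ on $\supp\nabla\eta$, the bounds \eqref{phi0} and \eqref{w} yield $J=o(1)$. This contradicts \eqref{J}, and proves the proposition, apart from Lemma \ref{lcorr}.

\begin{proof}[Proof of Lemma \ref{lcorr}]
We solve the Dirichlet problem for $L$ in $D\cap B_R$, with data $h$ (see \cite[Theorem 9.30]{GT}), and let $R\to\infty$ along a subsequence. Since $L=\Delta$ near $\partial D$, we obtain a solution $u\in C(\overline D)\cap W^{2,q'}_{loc}(D)$, with $|u|\leq1$ and $u=h$ on $\partial D$. We shall prove a Carleson measure estimate for $u$, and use it to compare $u$ with $h$. The integration by parts is a variant of that of Kenig and Pipher \cite{KP}, with a Green function in place of the vertical coordinate; compare \cite{F}.

Write $\delta:=\dist(\cdot,\partial D)$. Let $g$ be a positive harmonic function in $D$ which vanishes continuously on $\partial D$. We extend it by zero, and set $\mu:=\Delta g$. We recall some classical facts, with constants depending only on $n$; see \cite{JK} and \cite[Chapter 11]{CS}. The measure $\mu$ is doubling on $\partial D$, and has the same null sets as harmonic measure. For $x\in\partial D$, $r>0$, $Y\in D\cap B(x,r)$, and some $\kappa\in(0,1)$,
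\begin{equation}\label{g}
\begin{gathered}
\partial_{n+1}g\approx|\nabla g|\approx g/\delta\,,\qquad\mu(B(x,r))\approx r^{n-1}g(x+re),\\
(\delta(Y)/r)^{1/\kappa}\lesssim g(Y)/g(x+re)\lesssim(\delta(Y)/r)^\kappa.
\end{gathered}
\end{equation}
If $\zeta\in C_c^\infty(\ree)$, and $v$ is of class $W^{2,q'}_{loc}$ near $\overline D$, then
\begin{equation}\label{green}
\int_D\zeta g\,\Delta v=\int\zeta v\,d\mu+\int_Dv\,(2\nabla\zeta\cdot\nabla g+g\Delta\zeta).
\end{equation}
We shall apply this identity to translates $v(\cdot+te)$, and let $t\to0$. Set
\[
\|f\|_*^2:=\sup_{x\in\partial D,\,r>0}\frac1{\mu(B(x,r))}\int_{D\cap B(x,r)}|f|^2g\,.
\]
When estimating such a norm, we may normalize so that $x=0$, $r=1$ and $g(e)=1$. We then take $\zeta$ to be a standard cutoff, equal to $1$ on $B_1$ and supported in $B_2$.

\smallskip
\noindent{\em The coefficients.} Let $a(Y):=\alpha_A(Y,\delta(Y)/1000)$. We have $a(Y)\lesssim\alpha_A(x+te,t/100)$ whenever $x\in\partial D$ and $|Y-x-te|\leq\delta(Y)/1000$. By \eqref{g} and doubling, the set of such pairs $(x,t)$ has $d\mu\,dt/t$ measure at least $c\,g(Y)\delta(Y)^{n-1}$. By Fubini's theorem and \eqref{small}, $\|a/\delta\|_*\lesssim\eps$.

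Let $\bar A$ be obtained by patching together the means of $A$ over sufficiently small Whitney cubes, with a smooth partition of unity. Then $\bar A-I$ has compact support in $D$, $|\bar A-I|\leq\eps$, and
\begin{equation}\label{Abar}
\|\nabla\bar A\|_*+\|(A-\bar A)/\delta\|_*\lesssim\|a/\delta\|_*\lesssim\eps.
\end{equation}

\noindent{\em The direction of $\nabla g$.} Set $N:=\nabla g/|\nabla g|$. We assert that
\begin{equation}\label{N}
\|\nabla N\|_*\lesssim1.
\end{equation}
This is an estimate of the type found in \cite{FKP}. For unit vectors $\xi$ close to $e$, the function $k:=\partial_\xi g$ is harmonic and comparable to $g/\delta$. Such vectors span $\ree$, so it is enough to bound $\|\nabla k/k\|_*$. We apply \eqref{green} to $v:=-\log k(\cdot+te)$, for which $\Delta v=|\nabla v|^2$. By \eqref{g}, for $0<t<1$,
\[
\int\zeta v\,d\mu\leq\int\frac{\zeta(x)\,d\mu(x)}{k(x+te)}\lesssim\int_{B_2}\frac{t^n\,d\mu(x)}{\mu(B(x,t))}\lesssim1,
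\]
where in the last step we have covered $\partial D\cap B_2$ by $Ct^{-n}$ balls of radius $t/2$. The last integral in \eqref{green} is also bounded, since $|v|\lesssim\log(C/\delta)$ and $|\nabla g|\lesssim\delta^{\kappa-1}$ in $D\cap B_2$. Fatou's lemma gives \eqref{N}.

\smallskip
\noindent{\em The equation.} Put $b:=(\bar AN\cdot N)^{-1}$ and $Z:=b\bar A-I$, so that $ZN\cdot N=0$. Define
\[
P_{kl}:=Z_{kl}-N_k(ZN)_l+(ZN)_kN_l\,.
\]
The symmetric part of $P$ is $Z$, and $\sum_kP_{kl}\,\partial_kg=0$. Moreover, $P$ has compact support in $D$, with $|P|\lesssim\eps$ and $|\nabla P|\lesssim|\nabla\bar A|+\eps|\nabla N|$. Multiplying the equation $Lu=0$ by $bg$, we obtain
\begin{equation}\label{eqn}
g\Delta u=-\dv(gP\nabla u)+gf\,,\qquad f:=\sum_{k,l}\partial_kP_{kl}\,\partial_lu-b\,(A-\bar A):\nabla^2u.
\end{equation}
Let $S:=\|\nabla u\|_*$. Interior $W^{2,2}$ estimates and Poincar\'e's inequality give $\|\delta\nabla^2u\|_*\lesssim S$. Hence, by \eqref{Abar}, \eqref{N} and the Cauchy-Schwarz inequality,
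\begin{equation}\label{f}
\int_{D\cap B(x,r)}g\,|f|\lesssim\eps S\,\mu(B(x,r)).
\end{equation}

\noindent{\em The Carleson measure estimate.} Applying \eqref{green} to the translates of $u^2$, we find, in the normalized situation, that
\[
\int_D\zeta g\,|\nabla u|^2\leq C-\int_D\zeta u\,g\Delta u\,.
\]
This shows first that $S<\infty$. Indeed, $\Delta u$ is integrable, with compact support in $D$, and $\mu(B(x,r))$ is bounded below when $B(x,2r)$ meets that support. Next, by \eqref{eqn} and \eqref{f}, the last integral is at most $C\eps(S^2+S)$ in absolute value. Thus $S^2\leq C+C\eps(S^2+S)$, and $S\leq C$ when $\eps$ is small.

\smallskip
\noindent{\em Comparison with $h$.} Let $v:=u-h$, which vanishes on $\partial D$. If $0\in\partial D$ and $g(e)=1$, then by \eqref{green}, \eqref{eqn} and \eqref{f}, for every $\zeta\in C_c^\infty(\ree)$,
\begin{equation}\label{weak}
\Big|\int_Dv\,(2\nabla\zeta\cdot\nabla g+g\Delta\zeta)\Big|=\Big|\int_Dg\,(P\nabla u\cdot\nabla\zeta+\zeta f)\Big|\leq C_\zeta\,\eps.
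\end{equation}

Suppose that the lemma fails for a sequence $\eps_j\to0$, with corresponding $D_j$, $g_j$, $v_j$. The hypotheses are invariant under translation and dilation, so we may assume that $0\in\partial D_j$, $|v_j(e)|>\sigma$ and $g_j(e)=1$. Along a subsequence, the graphs converge locally uniformly to the boundary of a domain $D$ of the same type, and $g_j$ converges to the corresponding function $g$. Also, $v_j$ converges locally uniformly in $D$ to a bounded harmonic function $v$, with $|v(e)|\geq\sigma$. By \eqref{g}, the $\nabla g_j$ are uniformly integrable on bounded sets. Hence the left side of \eqref{weak} vanishes for the limit $v$.

A bounded harmonic function in $D$ has non-tangential limits $v^*$ at $\mu$-a.e. point, and is their Poisson integral \cite{JK}. Applying \eqref{green} to the translates of $v$, we find that $\int\zeta v^*d\mu=0$ for every $\zeta$. Thus $v\equiv0$, a contradiction.
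\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s6}

We may assume that $\varpi\leq1$. Let $\eps>0$ be a small constant, and set $\beta_k:=\eps\,\varpi(2^{-k})$ for $k\geq0$, so that $\sum\beta_k^2=\infty$. We begin in the plane, with complex coordinate $z=x+it$. Let $\chi\in C_c^\infty((-1,1))$ equal $1$ on $[-1/2,1/2]$, and define
\[
\Phi(z):=z+i\sum_{k\geq0}\beta_k2^{-k}\chi(2^kt)\cos(2^kz).
\]
This map is continuous, and smooth for $t\neq0$. It sends the real axis onto the graph $\Gamma$ of $\varphi(x):=\sum\beta_k2^{-k}\cos(2^kx)$.

Put $a:=\Phi_t-i\Phi_x=i\sum\beta_k\chi'(2^kt)\cos(2^kz)$. Let $b$ be the primitive in $x$ of $-(ia_x+a_t)$ which is periodic with mean zero. Then $\Xi:=\Phi_x+b$ satisfies $\Xi_x=-\Phi_{tt}$. The functions $a$ and $b$ involve only frequencies $2^k\approx1/|t|$, and $|\operatorname{Im}\sin(2^kz)|\lesssim2^k|t|$ when $2^k|t|\leq1$. Therefore
\begin{equation}\label{Phi}
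\begin{gathered}
|\operatorname{Re}\Phi_x-1|+|t|\,|\nabla\Phi_x|\lesssim\eps\,,\qquad|\Phi_x|\lesssim\log(2+1/|t|),\\
|a|+|b|+|t|\big(|\nabla a|+|\nabla b|\big)\lesssim\eps\,\varpi(|t|).
\end{gathered}
\end{equation}
For small $\eps$, it follows that $D\Phi\,\xi\cdot\xi\geq|\xi|^2/2$. Integrating along non-horizontal segments, and using continuity, we get $|\Phi(z)-\Phi(z')|\geq|z-z'|/2$. Hence $\Phi$ is a homeomorphism of the plane, with Lipschitz inverse.

On $B(z,|t|/2)$, the map $D\Phi$ differs by $O(\eps)$ from multiplication by $\Phi_x(z)$. Together with an integration of \eqref{Phi} in $t$, this gives
\begin{equation}\label{cork}
\dist(\Phi(z),\Gamma)\approx|t|\,|\Phi_x(z)|\approx|\Phi(z)-\Phi(x)|.
\end{equation}

We now regard complex numbers as vectors. We set $A:=I$ on $\Gamma$, and elsewhere
\[
A\circ\Phi:=|\Phi_x|^{-2}\Big(\Phi_t\otimes\Phi_t+\tfrac12\big(\Phi_x\otimes\Xi+\Xi\otimes\Phi_x\big)\Big).
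\]
The right side equals $I$ when $a=b=0$. Thus, by \eqref{Phi},
\[
|A\circ\Phi-I|+|t|\,|\nabla(A\circ\Phi)|\lesssim\eps\,\varpi(|t|).
\]
Since $\varpi$ is concave and $\Phi^{-1}$ is Lipschitz, $A$ has modulus of continuity $C\eps\varpi\leq\varpi$, and satisfies \eqref{eqell}. If $\phi\in W^{2,q'}_{loc}$ off $\Gamma$, and $f:=\phi\circ\Phi$, then the chain rule and the relation $\Xi_x=-\Phi_{tt}$ give
\begin{equation}\label{div}
t\,|\Phi_x|^2\,(L\phi)\circ\Phi=\partial_t(tf_t-f)+\partial_x\big(t\,(\nabla\phi\circ\Phi)\cdot\Xi\big).
\end{equation}

When $n\geq2$, we adjoin variables $y\in\mathbb{R}^{n-1}$, on which $\Phi$ acts as the identity, and we add $\Delta_y$ to $L$. The additional term in \eqref{div} is a divergence in $y$. Let
\[
Q:=(-2,2)^{n+1},\qquad\Omega_1:=\Phi(Q\cap\{t>0\}),\qquad\Omega_2:=\Phi(Q\cap\{t<0\}),
\]
and let $\mu$ be the image under $\Phi$ of Lebesgue measure on the cube $(-1,1)^n\subset\{t=0\}$.

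\medskip
\noindent\textbf{Claim 5}: $\mu\ll\omega_1$ and $\mu\ll\omega_2$.

\medskip
\noindent\textbf{Claim 6}: At $\mu$-a.e. point $X$,
\[
\liminf_{r\to0}r^{-n}\mu(B(X,r))=0\,,\qquad c\leq\limsup_{r\to0}r^{-n}\mu(B(X,r))\leq C.
\]

Given the claims, let $E\subset\supp\mu$ be a Borel set of full $\mu$ measure, on which the conclusion of Claim 6 holds, and which is null for the parts of $\omega_1,\omega_2$ singular to $\mu$. By \cite[Theorem 6.9]{M}, $\Hn|_E\approx\mu$. Hence $\omega_1$, $\omega_2$ and $\Hn$ are mutually absolutely continuous on $E$, and $0<\Hn(E)<\infty$. A rectifiable set has positive lower density almost everywhere, so $E$ is purely $n$-unrectifiable. This proves the theorem.

\begin{proof}[Proof of Claim 5]
We treat $\omega_1$; the argument for $\omega_2$ is the same. Let $K\subset\supp\mu$ be compact, with $\omega_1(K)=0$. Choose continuous functions $f_k$, with $0\leq f_k\leq1$, which decrease to $1_K$, and set $u_k(X):=\int f_k\,d\omega_1^X$. By Harnack's inequality and interior estimates, $u_k\to0$ in $C^1_{loc}(\Omega_1)$.

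By \eqref{cork}, $\Omega_1$ has exterior corkscrews at all small scales along the graph. By the Krylov-Safonov boundary estimates (see \cite[Section 9.9]{GT}), $u_k$ attains its data continuously there. Let $\zeta\in C_c^\infty(\Phi(Q))$ be non-negative, and equal to $1$ on $\supp\mu$. By \eqref{cork} and the interior gradient estimate, $t|\Phi_x|\,|\nabla u_k\circ\Phi|$ is bounded on $\Phi^{-1}(\Omega_1\cap\supp\zeta)$, uniformly in $k$. For fixed $k$, it tends to $0$ with $t$.

We integrate \eqref{div} over $\{t>t_0\}$, with $\phi=\zeta u_k$, and let $t_0\to0$. This gives
\[
\mu(K)\leq\int_{\{t=0\}}(\zeta f_k)\circ\Phi=\int_{\{t>0\}}t\,|\Phi_x|^2\,\big(2A\nabla\zeta\cdot\nabla u_k+u_kL\zeta\big)\circ\Phi.
\]
The last integrand has bounded support, and is dominated by $C\log(2+1/t)$. Letting $k\to\infty$, we obtain $\mu(K)=0$.
\end{proof}

\begin{proof}[Proof of Claim 6]
By projection, $\mu(B(X,r))\leq Cr^n$. Let $s_k(x):=\sum_{l\leq k}\beta_l\sin(2^lx)$. By Taylor's formula,
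\[
\varphi(x+h)-\varphi(x)=-h\,s_k(x)+O(2^{-k})\,,\qquad|h|\leq2^{-k}.
\]
Let $X$ be the point of the graph above $(x,y)\in(-1,1)^n$. For large $k$, it follows that $\mu(B(X,2^{-k}))\leq C2^{-kn}/(1+|s_k(x)|)$, and that $\mu(B(X,C2^{-k}))\geq2^{-kn}$ if $|s_k(x)|\leq1$.

Since $|s_{k+1}-s_k|\leq1$, it now suffices to show that $s_k(x)$ is unbounded both above and below, for a.e. $x$. The set $\{\sup_ks_k<\infty\}$ is invariant under translation by dyadic rational multiples of $2\pi$, so it is null or has full measure. In the latter case, $s_k$ would be bounded a.e., since each $s_k$ is odd. This is ruled out by the Paley-Zygmund inequality, because $\|s_k\|_{L^4}\lesssim\|s_k\|_{L^2}\to\infty$ on $[0,2\pi]$; see \cite[Chapter V]{Z}. Thus $\sup_ks_k=\infty$ a.e., and by oddness $\inf_ks_k=-\infty$ a.e.
\end{proof}

\end{document}
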